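# Nilpotent Lie groups are not determined by their C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the isomorphism problem for C\*-algebras of simply connected nilpotent Lie groups in the negative. In every dimension at least 7 there is a continuum of pairwise non-isomorphic such groups with isomorphic C\*-algebras. We also classify the C\*-algebras of Métivier groups: they determine, and are determined by, the dimensions of the group and of its centre. The proof shows that strength of convergence, together with an index, classifies the relevant extensions.

## 1. Introduction

All nilpotent Lie groups here are connected and simply connected.

**The problem.** If two nilpotent Lie groups have isomorphic C\*-algebras, are they isomorphic? This question was stated by Lin and Ludwig [LL] and studied by Beltiţă and Beltiţă [BB1], who also asked the version with Morita equivalence.

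**Previous results.**

- Nilpotent Lie groups of dimension at most 5, the threadlike groups, and the free two-step group on three generators are determined among nilpotent Lie groups by their C\*-algebras [BB1].
- Heisenberg groups are so determined among all simply connected Lie groups [BB2, BB3].
- Counterexamples exist among non-nilpotent exponential groups [LL].
- The closest negative result for nilpotent groups is a family of non-isomorphic 7-dimensional groups with *homeomorphic unitary duals* [BB3, Example 4.7].
- The C\*-algebras of two-step groups and of Métivier groups are described in [GL] and [Cr].

To my knowledge, no two non-isomorphic nilpotent Lie groups were known to have isomorphic, or even Morita equivalent, C\*-algebras.

**New results.** Let $N$ be a nilpotent Lie group whose Lie algebra $\mathfrak n$ has dimension $2n>0$. Let $\mathfrak z=\mathbb R^m$ with $m\ge1$. Call a 2-cocycle $\omega:\Lambda^2\mathfrak n\to\mathfrak z$ *nonsingular* if $\omega_\xi=\xi\circ\omega$ is nondegenerate for all $\xi\in\mathfrak z^*\setminus0$. Let $G_\omega$ be the corresponding central extension of $N$.

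**Theorem A.** *Let $\omega,\omega':\Lambda^2\mathfrak n\to\mathfrak z$ be nonsingular cocycles. Suppose that $\omega_\xi^n$ and $(\omega'_\xi)^n$ define the same orientation of $\mathfrak n$ for one, hence every, $\xi\ne0$. Then $C^*(G_\omega)\cong C^*(G_{\omega'})$.*

**Theorem B.** *In every dimension at least $7$ there is a continuum of pairwise non-isomorphic nilpotent Lie groups with isomorphic C\*-algebras. They can be chosen pairwise non-quasi-isometric, and so that some contain lattices and others do not.*

There are only finitely many nilpotent Lie algebras of dimension at most 6, so 7 is optimal for infinite families. We do not decide whether a pair exists in dimension 6.

A *Métivier group* is a group $G_\omega$ with $\mathfrak n$ abelian and $\omega$ nonsingular. All groups of Heisenberg type are examples.

**Theorem C.** *Two Métivier groups have isomorphic C\*-algebras if and only if they have the same dimension and their centres have the same dimension. In particular, the complex Heisenberg group of real dimension $10$ shares its C\*-algebra with a continuum of other two-step groups.*

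**Method.** Hazlewood and an Huef [HH], following [Lu, AH], showed that the ratio of the measures of converging orbits to the measure of their limit counts the orthogonal vectors that approximate a pure state of the limit. We apply this idea to the coadjoint orbits $\xi+\mathfrak n^*$, which converge to $\mathfrak n^*$ as $\xi\to0$. Their measure ratio is
$$t(\xi)=(2\pi)^n/|\operatorname{Pf}\omega_\xi|,$$
which tends to infinity.

We match representations of the two groups that have the same ratio $t$. The matched families are unitarily equivalent modulo operators of rank $o(t)$. The ratio also provides continuous families of any $o(t)$ orthogonal vectors for every pure state (Lemma 5.1), and these absorb the error.

The division into a tracial step and a $KK$-theoretic step is modelled on Schafhauser's trace-kernel method [Sc]. Here it must be carried out with continuous parameters, in order to obtain an exact isomorphism.

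## 2. A uniqueness theorem

Let $Y$ be a finite simplicial complex, $X=Y\times[1,\infty)$ and $d=\dim X$. We write $x=(y,t)$. Limits in $x$ are taken as $t\to\infty$, uniformly in $y$.

Let $H=\ell^2(\mathbb N)$ and $\mathcal K=\mathcal K(H)$, and let $P_r$ project onto the first $r$ coordinates. Put
$$\mathcal E=C_b(X,\mathcal K),\qquad \mathcal E_0=C_0(X,\mathcal K),\qquad E=\mathcal E/\mathcal E_0 .$$
A *unitary field* is a strongly continuous map $X\to U(H)$. It is a multiplier of each of these algebras. Since $\mathcal E_0$ is contractible, evaluation at $t=1$ defines
$$\operatorname{ind}:K_0(E)\cong K_0(\mathcal E)\to K^0(Y).$$

For a von Neumann algebra with a faithful normal semifinite trace $\tau$, put
$$\nu_\epsilon(a)=\tau\big(1_{(\epsilon,\infty)}(|a|)\big),\qquad \delta(a)=\inf_{\epsilon>0}\big(\epsilon+\nu_\epsilon(a)\big).$$
The following inequalities are standard [FK], where $\|c\|\le1$:
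$$\nu_{\epsilon+\epsilon'}(a+b)\le\nu_\epsilon(a)+\nu_{\epsilon'}(b),\qquad \nu_\epsilon(ca)\le\nu_\epsilon(a)=\nu_\epsilon(a^*)\le\epsilon^{-2}\|a\|_2^2. \tag{1}$$
Thus $\delta$ is subadditive, and multiplication is $\delta$-continuous on norm-bounded sets. Convergence in norm or in $\|\cdot\|_2$ implies $\delta$-convergence.

Write $\nu^t_\epsilon$ and $\delta^t$ for these functions on $(B(H),\operatorname{Tr}/t)$. For $e\in\mathcal E$ put $\delta(e)=\limsup\delta^t(e_x)$. Then
$$\mathcal J=\{e:\delta(e)=0\}=\{e:\nu^t_\epsilon(e_x)\to0\text{ for all }\epsilon>0\}$$
is a closed ideal containing $\mathcal E_0$. Put $J=\mathcal J/\mathcal E_0$ and $Q=E/J$. The function $\delta$ defines a metric on $Q$.

**Standing assumptions for §§2–5.** Let $H_0\neq0$ be a separable Hilbert space, and let
$$M=L^\infty(0,\infty)\,\bar\otimes\, B(H_0),\qquad \tau=\textstyle\int\otimes\operatorname{Tr}.$$
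Let $M_0=\{a:\nu_\epsilon(a)<\infty\text{ for all }\epsilon>0\}$; this is the norm closure of $M\cap L^2(M)$. Let $A\subset M_0$ be a separable type I C\*-algebra, weakly dense in $M$, with $K_0(A)\cong\mathbb Z$ and $K_1(A)=0$. Since $1\notin M_0$, the algebra $A$ is nonunital.

For $e\in\mathcal E$ and $a\in M_0$, write $e\sim a$ if, whenever $0<\epsilon<\epsilon'$,
$$\limsup\nu^t_{\epsilon'}(e_x)\le\nu_\epsilon(a),\qquad \nu_{\epsilon'}(a)\le\liminf\nu^t_\epsilon(e_x).$$
By (1), this relation depends only on the class of $e$ in $Q$, and it is $\delta$-closed in $Q\times M_0$. It implies $\delta(e)\le\delta(a)$. A $*$-homomorphism $\phi:A\to E$ *has density $\tau$* if $\phi(a)\sim a$ for all $a\in A$.

**Theorem 2.1.** *Suppose $\phi,\psi:A\to E$ have density $\tau$ and $\operatorname{ind}\circ\phi_*=\operatorname{ind}\circ\psi_*$ on $K_0(A)$. Then $\psi=\operatorname{Ad}U\circ\phi$ for a unitary field $U$.*

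We use the following published results, in which $B$ is a separable C\*-algebra.

**(UCT)** [RS]. For $A$ as above, the natural map $KK(A,B)\to\operatorname{Hom}(K_0(A),K_0(B))$ is bijective.

**(Stable uniqueness)** [DE, Ka]. Let $\phi,\psi:A\to\mathcal M(B)$ be $*$-homomorphisms that agree modulo $B$, with $[\phi,\psi]=0$ in $KK(A,B)$. Let $\theta$ be a faithful representation of $A$ of infinite multiplicity on a separable Hilbert space $H_\theta$. Consider the Hilbert $B$-module $\mathcal X=B\oplus(H_\theta\otimes B)$. Then there is a norm-continuous path of unitaries $(u_s)_{s\geq0}$ in $1+\mathcal K(\mathcal X)$ with
$$u_s(\phi\oplus\theta)(a)u_s^*\to(\psi\oplus\theta)(a)\qquad(a\in A).$$
This combines the Dadarlat–Eilers theorem with Kasparov's theorem that $\theta\otimes1$ is absorbing, which applies because $A$ is nuclear and nonunital. See also [Sz].

## 3. Operators of small rank

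Write $\lambda_1(h)\ge\lambda_2(h)\ge\cdots$ for the singular values of a compact operator $h$. For $\zeta,\eta\in H$, write $\zeta\eta^*$ for the associated rank-one operator.

**Lemma 3.1.** *Let $h\in\mathcal E_+$. There are continuous maps $e_j:X\to H$, $j\geq1$, orthonormal at each point, such that $e_j(x)$ lies in the spectral subspace $L_j(x)$ of $h_x$ for the interval $(\lambda_{j+d}(h_x)-1/t,\infty)$.*

*Proof.* The spaces $L_j(x)$ increase with $j$, and $\dim L_j(x)\ge j+d$. Suppose $e_1,\dots,e_{j-1}$ have been constructed, and put
$$T_x=\Big(1-\sum_{i<j}e_i(x)e_i(x)^*\Big)\big(h_x-\lambda_{j+d}(h_x)+1/t\big)_+ .$$
This operator is norm-continuous in $x$ and has rank at least $d+1$. Its range lies in $L_j(x)$ and is orthogonal to the earlier vectors. It suffices to find a continuous $\eta:X\to H$ with $T_x\eta(x)\ne0$ everywhere, and to normalise $T\eta$.

Triangulate $X$ so finely that for each closed simplex $\Delta$ there is a $(d+1)$-dimensional subspace $F\subset H$ on which all $T_x$, $x\in\Delta$, are injective. We construct $\eta$ by induction over the skeleta.

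Given $\eta$ on $\partial\Delta$, extend it continuously to $\Delta$. The orthogonal projection of $T_x\eta(x)$ onto $T_xF$ equals $T_xf(x)$ for a continuous $f:\Delta\to F$. Since $\dim\Delta<\dim_{\mathbb R}F$, there are arbitrarily small continuous maps $g:\Delta\to F$ with $f+g$ nowhere zero. Choose a continuous $\chi:\Delta\to[0,1]$ that vanishes on $\partial\Delta$ and equals 1 outside a neighbourhood of $\partial\Delta$ on which $\|T\eta\|$ is bounded away from zero. For small $g$, the map $\eta+\chi g$ is the required extension. ∎

Let $\mathcal R$ be the directed set of nondecreasing functions $r:[1,\infty)\to\mathbb N$ with $r(t)/t\to0$.

**Lemma 3.2.** *For $a\in\mathcal J_+$ there are $c\in\mathcal J$ and $r\in\mathcal R$ with $c^*c-a\in\mathcal E_0$ and $c_x=P_{r(t)}c_x$ for all $x$.*

*Proof.* Choose positive $\epsilon(t)\to0$ so slowly that $a'_x=(a_x-\epsilon(t))_+$ has rank $o(t)$. Choose a locally finite triangulation of $X$ such that $t$ varies by at most 1 on each simplex, and the oscillation of $a$ on simplices tends to zero at infinity. After barycentric subdivision, the vertices can be coloured by $0,\dots,d$ so that adjacent vertices have different colours. Let $f_v$ be the barycentric coordinate function of the vertex $v=(y_v,t_v)$.

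Choose $c_v$ with $c_v^*c_v=a'_v$ whose range is spanned by the first $\operatorname{rank}a'_v$ basis vectors with index congruent, modulo $d+1$, to the colour of $v$. Put $c=\sum_v f_v^{1/2}c_v$. Cross terms vanish, so $c^*c=\sum_v f_va'_v\in a+\mathcal E_0$. Finally take
$$r(t)=(d+1)\big(1+\max\{\operatorname{rank}a'_v:t_v\le t+1\}\big).\qquad∎$$

**Lemma 3.3.** *The composite $K_0(J)\to K_0(E)\to K^0(Y)$ is injective.*

*Proof.* Since $K_0(J)=K_0(\mathcal J)$, it suffices to show that every class in $K_0(\mathcal J)$ comes from the subalgebra $C(Y,\mathcal K)$ of functions independent of $t$.

For $r\in\mathcal R$ let $\mathcal J_r=\{e\in\mathcal E:e_x=P_{r(t)}e_xP_{r(t)}\}$. The closure $\mathcal J'$ of $\bigcup_r\mathcal J_r$ is a hereditary subalgebra of $\mathcal J$ containing $\mathcal E_0$. It is full, because $cc^*\in\mathcal J_r$ in Lemma 3.2. The inclusion of a full hereditary subalgebra induces an isomorphism in K-theory; separability is not needed [Ex]. So every class is represented by a projection $p$ in a matrix algebra over some unitisation $\mathcal J_r^+$, minus its scalar part.

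Regard $p$ as a path $p(t)$. Choose $1=t_0<t_1<\cdots\to\infty$ with $\|p(t)-p(t_k)\|<1$ on $[t_k,t_{k+1}]$. Starting with $u(1)=1$, define on that interval
$$z(t)=p(t)p(t_k)+(1-p(t))(1-p(t_k)),\qquad u(t)=z(t)|z(t)|^{-1}u(t_k).$$
Then $p(t)=u(t)p(1)u(t)^*$. Since $r$ is nondecreasing, $u$ is a unitary matrix over $\mathcal J_r^+$. Hence $p$ is equivalent to the constant path $p(1)$. ∎

## 4. Uniqueness modulo small rank

**Lemma 4.1.** *Let $(w_l)$ be a sequence of contractions in $Q$. Let $a_k,b_k\in Q\cup\{1\}$ and $c_k\in Q$ for $k\in\mathbb N$. There is a contraction $w\in Q$ with*
$$\delta(a_kwb_k-c_k)\le2\limsup_l\delta(a_kw_lb_k-c_k)\quad\text{for all }k.$$
*In particular, closed norm balls of $Q$ are $\delta$-complete.*

*Proof.* Lift all the elements, with the $w_l$ lifted to contractions. Choose $t_l\uparrow\infty$ such that
$$\delta^t\big((a_kw_jb_k-c_k)_x\big)\le\delta(a_kw_jb_k-c_k)+1/l$$
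for $t\ge t_l$, $k\le l$ and $j\in\{l,l+1\}$. On $Y\times[t_l,t_{l+1}]$, let $w$ interpolate linearly from $w_l$ to $w_{l+1}$. For $t\le t_1$ put $w=w_1$. Subadditivity gives the estimate. For completeness, take $a_k=b_k=1$ and $c_k=w_k$. ∎

**Lemma 4.2.** *If $\phi$ has density $\tau$, the induced map $A\to Q$ extends to a $*$-homomorphism $\bar\phi:M_0\to Q$ with $\bar\phi(a)\sim a$ for all $a\in M_0$.*

*Proof.* The unit ball of $A$ is $\delta$-dense in that of $M_0$. Indeed, let $a\in M\cap L^2(M)$ be a contraction. The algebra $A$ has an approximate unit in $A\cap L^2(M)$, and this converges strongly to 1. So $\|a-ae\|_2$ is small for some contraction $e\in A\cap L^2(M)$. By Kaplansky's theorem, $\|ae-be\|_2$ is small for some contraction $b\in A$.

The map $A\to Q$ does not increase $\delta$, so it extends on balls by Lemma 4.1. The algebraic operations and the relation $\sim$ pass to bounded $\delta$-limits. ∎

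**Proposition 4.3.** *If $\phi,\psi$ have density $\tau$, there is a unitary field $U$ with $U\phi(a)U^*-\psi(a)\in J$ for all $a\in A$.*

*Proof.* Write $M=\prod_{i\in\mathbb N}L^\infty[0,1]\,\bar\otimes\,B(H_0)$. Let $p^i_{jk}$ be the constant matrix units in the $i$-th factor, and let $s$ be the coordinate on $[0,1]$.

*Step 1: one corner.* Fix $i$. Put $p=p^i_{11}$ and $a=(2-s)p$. The spectrum of $a$ is $\{0\}\cup[1,2]$, and $C^*(a)=C[0,1]p$.

Take a positive lift of $\bar\phi(a)$ to $\mathcal E$. Apply to it a nonnegative continuous function that vanishes on $[0,\frac12]$ and is the identity on $[1,\infty)$. This gives a positive lift $h$ with $\operatorname{rank}h_x=O(t)$. Since $h\sim a$,
$$\lambda_j(h_x)\to2-s\ \text{ when }j/t\to s\in(0,1),\qquad t^{-1}\operatorname{Tr}h_x^2\to\alpha:=\int_0^1(2-s)^2\,ds.$$

Take $e_j$ from Lemma 3.1, put $\chi_j(t)=\min(1,(t-j)_+)$, and define $h'\in\mathcal E$ by
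$$h'_x=\sum_j\chi_j(t)(2-j/t)\,e_j(x)e_j(x)^* .$$
Then $t^{-1}\operatorname{Tr}(h'_x)^2\to\alpha$. Since $\langle h_xe_j,e_j\rangle\ge\lambda_{j+d}(h_x)-1/t$, we also have $\liminf t^{-1}\operatorname{Tr}(h_xh'_x)\ge\alpha$. Hence $t^{-1}\operatorname{Tr}(h_x-h'_x)^2\to0$, and $h'$ also lifts $\bar\phi(a)$.

For each $t$, at most one $\chi_j(t)$ lies strictly between 0 and 1. Functional calculus therefore shows that $\sum\chi_je_je_j^*$ lifts $\bar\phi(p)$.

Do the same for $\psi$, obtaining vectors $f_j$. The class $w_i\in Q$ of $\sum_j\chi_jf_je_j^*$ satisfies
$$w_i^*w_i=\bar\phi(p),\qquad w_iw_i^*=\bar\psi(p),\qquad w_i\bar\phi(a)=\bar\psi(a)w_i .$$

*Step 2: all corners.* Put
$$p_l=\sum_{i,j\le l}p^i_{jj},\qquad W_l=\sum_{i,j\le l}\bar\psi(p^i_{j1})\,w_i\,\bar\phi(p^i_{1j}),$$
omitting indices $j>\dim H_0$. Then $W_l$ is a partial isometry from $\bar\phi(p_l)$ to $\bar\psi(p_l)$. It intertwines $\bar\phi$ and $\bar\psi$ on
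$$A_l=\operatorname{span}\{fp^i_{jk}:f\in C[0,1],\ i,j,k\le l\}.$$
For $l'\ge l$ we have $W_{l'}\bar\phi(p_l)=W_l=\bar\psi(p_l)W_{l'}$. By Lemma 4.1 there is a contraction $W\in Q$ with $W\bar\phi(p_l)=W_l=\bar\psi(p_l)W$ for all $l$. Thus
$$W\bar\phi(b)W^*=\bar\psi(b),\qquad W^*W\bar\phi(b)=\bar\phi(b) \tag{2}$$
for $b\in\bigcup A_l$. This union is dense in $L^2(M)$, hence $\delta$-dense in $M_0$. So (2) holds for all $b\in A$.

*Step 3: a unitary.* Lift $W$ to a contraction $w\in\mathcal E$. By (2), the unitary
$$V=\begin{pmatrix}w&(1-ww^*)^{1/2}\\-(1-w^*w)^{1/2}&w^*\end{pmatrix}$$
conjugates $\phi\oplus0$ to $\psi\oplus0$ modulo $M_2(J)$.

Identify $H$ with $L^2(0,1)$ and $H\oplus H$ with $L^2(0,2)$. For $s\ge1$, consider the homeomorphism $[0,1]\to[0,2]$ that is the identity on $[0,1-1/s]$ and affine on the rest. It induces a unitary $R_s:H\to H\oplus H$. The path $R_s$ is strongly continuous, and $R_skR_s^*\to k\oplus0$ uniformly for $k$ in compact subsets of $\mathcal K$.

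Fix lifts of countable dense subsets of $\phi(A)$ and $\psi(A)$. If the continuous function $s(t)$ grows fast enough, then $R_{s(t)}e_xR_{s(t)}^*-e_x\oplus0\to0$ for each of these lifts $e$. Take $U_x=R_{s(t)}^*V_xR_{s(t)}$. ∎

## 5. Absorbing the error

The next lemma converts measure accumulation into orthogonal vectors for a pure state.

**Lemma 5.1.** *Let $\phi$ have density $\tau$ and let $\rho$ be a pure state of $A$. Let $k\in J_+$, and let $C\subset J$ be a separable C\*-subalgebra. There is $v\in J$ with*
$$v^*v=k,\qquad Cv=0,\qquad v^*\phi(a)v=\rho(a)k\quad(a\in A).$$

*Proof.* Let $L=\{a\in A:\rho(a^*a)=0\}$. Since $\rho$ is pure, $\ker\rho=L+L^*$ [Di, §2.9]. By Kadison transitivity, there is a positive contraction $b\in A$ with $\rho(b)=1$. Let $z$ be strictly positive in $L\cap L^*$, so that $L=\overline{Az}$. Let $g$ be strictly positive in $C$.

Lift $\phi(b)-\phi(z)-g$ to a self-adjoint $h\in\mathcal E$ with $h\le1$. Since $g\in J$, we have $h_+\sim(b-z)_+$. The latter element has norm 1 because $\rho(b-z)=1$. As $\tau$ is faithful, $\liminf\nu^t_\epsilon((h_x)_+)>0$ for every $\epsilon<1$. Consequently
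$$\lambda_{r(t)+d}\big((h_x)_+\big)\to1\quad\text{for every }r\in\mathcal R. \tag{3}$$

Apply Lemma 3.2 to a positive lift of $k$, obtaining $c$ and $r$. Apply Lemma 3.1 to $h_+$. Let $T_x$ be the isometry sending the $j$-th basis vector to $e_j(x)$, and put $v_x=T_xc_x$. This is norm-continuous and has rank at most $r(t)$. Its class $v\in J$ satisfies $v^*v=k$. By (3), $\|(1-h_x)v_x\|\to0$. Hence, in $E$,
$$v^*(1-\phi(b))v+v^*\phi(z)v+v^*gv=0 .$$
All three terms are positive, so all vanish. Therefore $\phi(b)v=v$, $\phi(L)v=0$ and $Cv=0$. The last assertion follows because $a-\rho(a)b\in L+L^*$. ∎

**Proof of Theorem 2.1.** Conjugation by a unitary field preserves density and acts trivially on $K_0(E)$. By Proposition 4.3 we may assume that $\phi$ and $\psi$ agree modulo $J$.

*Step 1: the $KK$-class vanishes.* Let $F$ run through the separable C\*-subalgebras of $E$ that contain $\phi(A)\cup\psi(A)$. The pair $(\phi,\psi)$ defines compatible classes in $KK(A,F\cap J)$.

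Apply these classes to a generator $\beta$ of $K_0(A)$. We obtain an element of $\varinjlim K_0(F\cap J)=K_0(J)$ whose image in $K_0(E)$ is $\phi_*\beta-\psi_*\beta$. This element is zero by Lemma 3.3. By the UCT, we may therefore fix $F$ such that $[\phi,\psi]=0$ in $KK(A,B)$, where $B=F\cap J$.

*Step 2: embedding the absorbing module.* Let $k$ be strictly positive in $B$. Choose pure states $\rho_1,\rho_2,\dots$ of $A$, each repeated infinitely often, such that the sum $\theta=\bigoplus\pi_i$ of their GNS representations is faithful. Let $\eta_i$ be the cyclic vectors.

Use Lemma 5.1 inductively to choose $v_i$ for the data
$$\rho_i,\qquad k,\qquad C=C^*\big(B,\ \phi(A)v_1,\dots,\phi(A)v_{i-1}\big).$$
On a dense submodule of $\mathcal X=B\oplus(H_\theta\otimes B)$, define a map into $J$ by
$$\iota\Big(b_0\oplus\sum_l\pi_{i_l}(a_l)\eta_{i_l}\otimes k^{1/2}b_l\Big)=b_0+\sum_l\phi(a_l)v_{i_l}b_l .$$
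We have $B\phi(A)v_i=0$. Also, $v_j^*\phi(a)v_i$ equals $\rho_i(a)k$ if $i=j$, and is zero otherwise. Hence $\iota(\zeta)^*\iota(\zeta')=\langle\zeta,\zeta'\rangle$. So $\iota$ is well defined and extends to an isometric $B$-module map $\mathcal X\to J$.

The map $\iota$ intertwines $\phi\oplus\theta$ with left multiplication by $\phi$. It also intertwines $\psi\oplus\theta$ with left multiplication by $\psi$, because $\psi(a)-\phi(a)\in B$ annihilates $\phi(A)v_i$.

As for any inner-product-preserving module map, the rule $\zeta\langle\zeta',\cdot\rangle\mapsto\iota(\zeta)\iota(\zeta')^*$ defines a $*$-homomorphism $\Phi:\mathcal K(\mathcal X)\to J$. It respects both actions of $A$, and $\Phi(b\oplus0)=b$ for $b\in B$.

Let $1+k_s$ be the path given by stable uniqueness, and put $u_s=1+\Phi(k_s)$. The compact operator
$$(1+k_s)(\phi\oplus\theta)(a)-(\psi\oplus\theta)(a)(1+k_s)$$
tends to zero, and $\Phi$ maps it to $u_s\phi(a)-\psi(a)u_s$. Thus $u_s\phi(a)u_s^*\to\psi(a)$ in $E$.

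*Step 3: exact equivalence.* Lift $u_s$ to a norm-continuous path $\tilde u_s\in1+\mathcal E$. Fix a dense sequence $(a_j)$ in $A$, and lifts $f_j,g_j$ of $\phi(a_j),\psi(a_j)$. By compactness of bounded $s$-intervals, there are $t_l\uparrow\infty$ such that the following hold for $t\ge t_l$, $s\le l+1$ and $j\le l$:

- $\tilde u_{s,x}^*\tilde u_{s,x}$ and $\tilde u_{s,x}\tilde u_{s,x}^*$ are within $1/l$ of 1;
- $\|(\tilde u_sf_j\tilde u_s^*-g_j)_x\|\le\|u_s\phi(a_j)u_s^*-\psi(a_j)\|+1/l$.

Let $s(t)$ be piecewise linear with $s(t_l)=l$. For $t\ge t_2$, let $U_x$ be the unitary part of $\tilde u_{s(t),x}$. Extend $U$ constantly in $t$ for $t\le t_2$. Then $\operatorname{Ad}U\circ\phi=\psi$. ∎

## 6. Proof of Theorem A

Fix an inner product and an orientation on $\mathfrak n$. These normalise Pfaffians and Haar measure. Let $A=C^*(N)$, let $M$ be the group von Neumann algebra of $N$, and let $\tau$ be the Plancherel trace.

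The standing assumptions of §2 hold, for the following reasons.

- By the Plancherel theorem [CG, §4.3], $M=L^\infty(\Lambda,\mu)\,\bar\otimes\,B(H_0)$ with $\tau=\int d\mu\otimes\operatorname{Tr}$. Here $\Lambda$ is Zariski open in a nonzero vector space, and the density of $\mu$ is the modulus of a nonzero polynomial. This measure space is standard, atomless, σ-finite and infinite, so it is isomorphic to $(0,\infty)$.
- The algebra $A$ is separable and type I. It lies in $M_0$ because $C_c(N)\subset L^2(N)$.
- By Connes' Thom isomorphism [Co], $K_0(A)\cong\mathbb Z$ and $K_1(A)=0$, since $\dim N$ is even.

Write $G=G_\omega$, $\mathfrak g=\mathfrak n\oplus\mathfrak z$ and $Z=\exp\mathfrak z$. Let $Y$ be the unit sphere of $\mathfrak z^*$.

### 6.1 The extension

Let $\xi\ne0$. Since $\omega_\xi$ is nondegenerate, the coadjoint orbits in $\xi+\mathfrak n^*$ are open in it, so there is just one. Hence $G$ has a unique irreducible representation $\pi_\xi$ with central character $e^{i\xi}$, and it is infinite-dimensional. Kirillov's character formula [CG, MW] gives
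$$\operatorname{Tr}\pi_\xi(f)=t(\xi)\int_{\mathfrak z}f(\exp z)e^{i\xi(z)}\,dz\quad(f\in C_c^\infty(G)),\qquad t(\xi)=\frac{(2\pi)^n}{|\operatorname{Pf}\omega_\xi|}. \tag{4}$$
We identify $\mathfrak z^*\setminus0$ with $Y\times(0,\infty)$ by $\xi\mapsto(\xi/|\xi|,t(\xi))$. Then $\xi\to0$ corresponds to $t\to\infty$.

The algebra $C^*(G)$ is a $C_0(\mathfrak z^*)$-algebra with fibre $A$ at 0. Let $I$ be the kernel of $C^*(G)\to A$. Its spectrum is $\mathfrak z^*\setminus0$, and by (4) it has continuous trace. By the Dixmier–Douady theorems [Di, §§10.8–10.9], $I$ is the section algebra of a locally trivial bundle with fibre $\mathcal K$. This bundle is trivial if its Dixmier–Douady class vanishes.

A trivialisation $I\cong C_0(Y\times(0,\infty),\mathcal K)$ gives a homomorphism $C^*(G)\to\mathcal E$, $b\mapsto(\pi_x(b))_{x\in X}$. This induces a homomorphism
$$\phi_\omega:A\to E.$$
By the five lemma, $C^*(G)$ is then isomorphic to
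$$\Big\{(e,a)\in C_b(Y\times(0,\infty),\mathcal K)\oplus A:\ \lim_{t\to0}\sup_y\|e_{y,t}\|=0,\ \ [e|_X]=\phi_\omega(a)\Big\}. \tag{5}$$

**Lemma 6.1.** *For any trivialisation, $\phi_\omega$ has density $\tau$.*

*Proof.* Let $f\in C_c^\infty(G)$, let $a\in A$ be its image, and put $b_x=\pi_x(f)^*\pi_x(f)$. Applying (4) to convolution powers of $f^**f$ gives
$$t^{-1}\operatorname{Tr}(b_x^k)\to\tau\big((a^*a)^k\big)\qquad(k\ge1).$$
So the finite measures $g\mapsto t^{-1}\operatorname{Tr}(b_xg(b_x))$ on $[0,\|f\|_1^2]$ converge weakly to $g\mapsto\tau(a^*a\,g(a^*a))$. Testing against continuous functions that vanish near 0 gives $\phi_\omega(a)\sim a$. Such elements $a$ are dense in $A$, and $\sim$ is closed. ∎

### 6.2 The index

Let $\sigma_\omega(\xi)$ be the sign of $\operatorname{Pf}\omega_\xi$. It is locally constant on $Y$, so it defines an element of $K^0(Y)$.

**Proposition 6.2.** *There is $\beta\in K_0(A)$, independent of $\omega$, with the following property. The ideal $I$ has a trivialisation for which $\operatorname{ind}((\phi_\omega)_*\beta)=\sigma_\omega$.*

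The proof uses two standard tools: a half-kernel vanishing estimate, as in [Br], and an $L^2$-index computation, as in [CM].

*Proof.* Let $V_1,\dots,V_{2n}$ be an oriented orthonormal basis of $\mathfrak n$. Let $\gamma_a$ be the corresponding anticommuting self-adjoint involutions on the spinor space $S=S^+\oplus S^-$. The grading operator is $\Gamma=\prod_j(i\gamma_{2j-1}\gamma_{2j})$. The spin Dirac operator of the left-invariant metric on $N$ has the form
$$D=-i\sum_a\gamma_aV_a+C_0,$$
where $C_0$ is a constant odd self-adjoint matrix. Use the same formula to define $D\in U(\mathfrak g)\otimes\operatorname{End}S$.

*Step 1: a K-theory class.* Let $D$ act on $C_c^\infty(G,\operatorname{End}S)$ by left convolution. It is a symmetric first-order operator with bounded propagation speed. By [Ch], it is essentially self-adjoint and $e^{isD}$ preserves $C_c^\infty$. So $e^{isD}$ is a strictly continuous unitary group of multipliers of $C^*(G)\otimes\operatorname{End}S$. In any unitary representation of $G$, this group preserves the Gårding space, which is therefore a core for its generator. Write $D_\xi$ for the generator in $\pi_\xi$.

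Suppose $\hat f\in C_c^\infty(\mathbb R)$ and $g\in C_c^\infty(Z)$. Then $f(D)g$ is convolution by a compactly supported distribution. This distribution is smooth: with $\Delta_Z$ the positive Laplacian of $Z$, the operator $D^2+\Delta_Z$ is elliptic, and every $(D^2+\Delta_Z)^kf(D)g$ is bounded.

Hence, for compact $\Xi\subset\mathfrak z^*$ and every $f\in C_0(\mathbb R)$, the multiplier $f(D)$ restricts to an element of $C^*(G)|_\Xi\otimes\operatorname{End}S$. Take $\Xi=\{0\}\cup\{t\ge t_0\}$, where $t_0\le1$ will be small. With $p_-=(1-\Gamma)/2$, the graph projection
$$p(D)=p_-+(\Gamma+D)(1+D^2)^{-1}$$
defines a class $\tilde\beta=[p(D)]-[p_-]\in K_0(C^*(G)|_\Xi)$. Its value $\beta\in K_0(A)$ at $\xi=0$ involves only the Dirac operator of $N$, so it does not depend on $\omega$.

*Step 2: a spectral gap for large $\xi$.* Fix $\xi\neq0$ and put $\sigma=\sigma_\omega(\xi)$. Change the orthonormal basis, and the $\gamma_a$ with it, so that
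$$\omega_\xi=\sum_j\mu_jV_{2j-1}^*\wedge V_{2j}^*,\qquad\mu_j>0.$$
The commuting involutions $\Gamma_j=i\gamma_{2j-1}\gamma_{2j}$ now have product $\sigma\Gamma$. Put $\mu=\sum\mu_j$. On $S^{-\sigma}$ their product is $-1$, so there
$$\sum_j\mu_j\Gamma_j\le\mu-2\min_j\mu_j.$$

Let $T_a=-i\,d\pi_\xi(V_a)$. Then $[T_a,T_b]$ equals $-i\omega_\xi(V_a,V_b)$ plus a linear combination of the $T_c$, with coefficients bounded independently of $\xi$ and of the basis.

Let $u$ be a smooth unit vector with values in $S^{-\sigma}$, and put $R=(\sum\|T_au\|^2)^{1/2}$. Sum the inequalities
$$\|T_{2j-1}u\|^2+\|T_{2j}u\|^2\ge|\langle[T_{2j-1},T_{2j}]u,u\rangle|,$$
and separately expand $(\sum\gamma_aT_a)^2$. For a constant $c$ independent of $\xi$, we obtain
$$R^2\ge\mu-cR,\qquad\|(D_\xi-C_0)u\|^2\ge R^2-cR-\mu+2\min_j\mu_j .$$
The first inequality gives $R\ge\sqrt\mu-c$. So, once $\sqrt\mu\ge2c$,
$$\|(D_\xi-C_0)u\|^2\ge2\min_j\mu_j-3c\sqrt\mu .$$
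All the $\mu_j$ are comparable to $|\xi|$. Hence $D_\xi^2\ge1$ on the $S^{-\sigma}$ part for large $|\xi|$. The two graded parts of $D_\xi^2$ have the same nonzero spectrum. So $D_\xi$ has no nonzero spectrum in $(-1,1)$, and its kernel lies in the $S^\sigma$ part.

*Step 3: the kernel is a line.* The representation induced from the character $e^{i\xi}$ of $Z$ is a multiple of $\pi_\xi$. In it, $D$ acts as the Dirac operator of $N$ twisted by a line bundle of curvature $i\omega_\xi$. Let $k_s$ be its heat kernel.

Formula (4), applied to $f^**f$, says that the squared Hilbert–Schmidt norm in $\pi_\xi$ is $t(\xi)$ times the squared $L^2(N)$-norm of the convolution kernel. By continuity this holds for square-integrable kernels. Applying it to the two graded parts of $e^{-sD^2/2}$ gives
$$\sigma\dim\ker D_\xi=\operatorname{Str}e^{-sD_\xi^2}=t(\xi)\operatorname{str}k_s(e,e).$$

Let $s\to0$. By the local index theorem [BGV, Ch. 4], $\operatorname{str}k_s(e,e)$ tends, up to sign, to the top-degree coefficient of $\hat A(N)\wedge e^{\omega_\xi/2\pi}$. Here $\hat A(N)$ is the $\hat A$-form of the fixed metric. This coefficient is $(2\pi)^{-n}\operatorname{Pf}\omega_\xi+O(|\xi|^{n-1})$. Thus $\dim\ker D_\xi=1+O(|\xi|^{-1})$, and the dimension is 1 for large $|\xi|$.

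*Step 4: conclusion.* Choose $t_0$ so small that Steps 2 and 3 apply on $Y_0=Y\times\{t_0\}$. By the spectral gap, the kernel projections form a rank-one projection $q\in I|_{Y_0}\otimes\operatorname{End}S$. So the Dixmier–Douady class vanishes on $Y_0$. Since $Y_0$ is a deformation retract of $\mathfrak z^*\setminus0$, the bundle of $I$ is trivial.

In a trivialisation, $[q]\in K^0(Y)$ is the class of a line bundle $\mathcal L$. The Hilbert bundle $H\otimes\mathcal L^*$ is trivial. Trivialising it gives a $C(Y)$-linear automorphism of $C(Y,\mathcal K)$ that multiplies K-theory classes by $[\mathcal L^*]$. So we may choose the trivialisation of $I$ with $[q]=1$.

On $Y_0$, the projections $p(sD)$ converge in norm to $p_-+\Gamma q$ as $s\to\infty$. Thus $\tilde\beta|_{Y_0}=\sigma_\omega[q]=\sigma_\omega$. By homotopy invariance the same holds on $Y\times\{1\}$. The image of $\tilde\beta$ in $K_0(\mathcal E)$ lifts $(\phi_\omega)_*\beta$, which proves the proposition. ∎

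### 6.3 End of the proof

Apply §§6.1–6.2 to both $\omega$ and $\omega'$, each with its own coordinate $t$. By hypothesis $\sigma_\omega=\sigma_{\omega'}$. The class $\beta$ maps to a class of rank $\pm1$, so it generates $K_0(A)\cong\mathbb Z$. Hence $\phi_\omega$ and $\phi_{\omega'}$ satisfy the hypotheses of Theorem 2.1.

Let $U$ be the resulting unitary field, extended constantly in $t$ for $t\le1$. Then $(e,a)\mapsto(UeU^*,a)$ is an isomorphism between the algebras (5) for $\omega$ and $\omega'$. ∎

## 7. Proofs of Theorems B and C

**Proof of Theorem B.** We use a classical family of Lie algebras. Let $\mathfrak n$ be the free two-step algebra with
$$[x_2,x_3]=y_1,\qquad[x_3,x_1]=y_2,\qquad[x_1,x_2]=y_3.$$
For $0<\lambda\le1$, define $\mathfrak g_\lambda=\mathfrak n\oplus\mathbb Rz$ by adding the brackets
$$[x_1,y_1]=z,\qquad[x_2,y_2]=\lambda z,\qquad[x_3,y_3]=-(1+\lambda)z.$$
The Jacobi identity holds because the three coefficients sum to zero. The cocycle has Pfaffian $\pm\lambda(1+\lambda)$, with sign independent of $\lambda$. By Theorem A, all the algebras $C^*(G_\lambda)$ are isomorphic. For fixed $k\ge0$, so are the algebras
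$$C^*(G_\lambda\times\mathbb R^k)=C^*(G_\lambda)\otimes C_0(\mathbb R^k).$$

Let $V\cong\operatorname{span}(x_1,x_2,x_3)$ be the quotient of $\mathfrak g_\lambda\oplus\mathbb R^k$ by its second centre. The triple bracket factors through $V$, and
$$[u,[v,w]]=\det(T_\lambda u,v,w)\,z,\qquad T_\lambda=\operatorname{diag}(1,\lambda,-1-\lambda).$$
An isomorphism between the algebras for $\lambda$ and $\lambda'$ therefore makes $T_{\lambda'}$ conjugate to a nonzero multiple of $T_\lambda$. Exactly two eigenvalues of such a multiple have the same sign, and the ratio of the smaller modulus to the larger is $\lambda$. Hence $\lambda=\lambda'$.

These groups are Carnot groups, so by Pansu's theorem [Pa] they are pairwise non-quasi-isometric. By Malcev's criterion [CG, Ch. 5], a nilpotent Lie group has a lattice exactly when its Lie algebra has a rational form. This holds for rational $\lambda$, and it holds for only countably many $\lambda$. ∎

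**Proof of Theorem C.** Suppose the dimensions agree. Write the groups as $G_\omega$ and $G_{\omega'}$, with the same abelian $\mathfrak n$ and the same $\mathfrak z$. Composing $\omega'$ with a reflection of $\mathfrak n$ changes the sign of its Pfaffian, but not the isomorphism class of the group. So we may assume the orientations agree, and Theorem A applies.

Conversely, the largest commutative quotient of $C^*(G_\omega)$ is $C_0(\mathbb R^{2n})$, and the kernel of the quotient map has spectrum $\mathbb R^m\setminus0$. Hence the algebra determines $n$ and $m$.

For the last assertion, take $\mathfrak n=\mathbb C^2\oplus\mathbb C^2$ and $\mathfrak z=\mathbb C=\mathbb R^2$. For $0<\lambda\le1$ put
$$\omega^\lambda\big((u,u'),(v,v')\big)=\det(u,v)+\operatorname{diag}(1,\lambda)\det(u',v').$$
The case $\lambda=1$ is the complex Heisenberg group. We have
$$|\operatorname{Pf}\omega^\lambda_\xi|=(\xi_1^2+\xi_2^2)(\xi_1^2+\lambda^2\xi_2^2),$$
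so all these cocycles are nonsingular. The group determines this quartic up to scaling and linear changes of variable. By unique factorisation, it determines the ratio of the smaller to the larger eigenvalue of one quadratic factor relative to the other. That ratio is $\lambda^2$, so the groups are pairwise non-isomorphic. ∎
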